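\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\SW}{\mathit{SW}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\CPbar}{\overline{\mathbb{CP}}{}^2}
\numberwithin{equation}{section}

\title{Detecting compactly supported diffeomorphisms of exotic $\mathbb{R}^4$'s}
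\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gompf asked whether a diffeomorphism of an exotic $\R^4$ that is trivial at infinity can fail to be isotopic to the identity. We show that it can. There is an exotic $\R^4$ for which the kernel of the map from the diffeotopy group to the diffeotopy group at infinity surjects onto a free abelian group of infinite rank. Our invariant is a direct limit along an exhaustion, as is end Floer homology. Along the way, we prove that two topological balls in a punctured simply connected $4$-manifold lie in a common topological ball after one of them is moved by a smooth isotopy.
\end{abstract}

\maketitle

\section{Introduction}

A rescaling argument shows that every orientation-preserving diffeomorphism of the standard $\R^4$ is isotopic to the identity. Gompf \cite{Gom18} discovered that exotic $\R^4$'s behave very differently: their diffeotopy groups can be uncountable. He detected his diffeomorphisms by their behavior outside of compact sets.

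For a smoothing $R$ of $\R^4$, let $\cD(R)$ be the group of isotopy classes of diffeomorphisms of $R$. Let $\cD^\infty(R)$ be the group of proper isotopy classes of germs of diffeomorphisms at infinity. There is a restriction homomorphism
\[ r\colon \cD(R)\to \cD^\infty(R). \]
Gompf proved that $\ker r$ is countable, and asked whether it is ever nontrivial \cite[Section 1]{Gom18}. The kernel consists of the classes with a compactly supported representative \cite[proof of Theorem 2.4]{Gom18}. So the question is whether a compactly supported diffeomorphism can fail to be isotopic to the identity, even when the isotopy is allowed to have noncompact support. We answer this question. Write $\Z^\infty$ for the free abelian group of countably infinite rank.

\begin{theorem}\label{thm:main}
There is an exotic $\R^4$, denoted $R$, with the following properties.
\begin{enumerate}
\item The kernel of $r\colon\cD(R)\to\cD^\infty(R)$ surjects onto $\Z^\infty$. In particular, it has elements of infinite order and is not finitely generated.
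\item The manifold $R$ is an open subset of a closed smooth $4$-manifold.
\end{enumerate}
Moreover, given a compact subset $K$ of any smoothing of $\R^4$, we may choose $R$ so that a neighborhood of $K$ embeds smoothly in it.
\end{theorem}

The phenomenon occurs for many diffeomorphism types:

\begin{corollary}\label{cor:many}
For each $n\ge 1$, there are continuum many pairwise nondiffeomorphic exotic $\R^4$'s for which $\ker r$ surjects onto $\Z^n$.
\end{corollary}

The main geometric input is an engulfing theorem. A \emph{flat ball} is a topologically embedded closed $4$-ball with bicollared boundary. A flat ball in a smooth manifold need not be contained in a smooth ball, so in general it cannot be shrunk by a smooth isotopy. Nevertheless:

\begin{theorem}\label{thm:engulf}
Let $W$ be a smooth manifold homeomorphic to the complement of a point in a closed simply connected $4$-manifold, and let $B,B'\subset W$ be flat balls. There is a diffeomorphism $\phi$ of $W$, smoothly isotopic to the identity with compact support, such that $B\cup\phi(B')$ lies in the interior of a flat ball.
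\end{theorem}

\subsection{Background and context}

The earlier results closest to ours are the following.

\begin{enumerate}
\item Gompf \cite{Gom18} showed that the image of $r$ can be uncountable and that its cokernel can be infinite. His arguments take place at infinity, and so cannot see the kernel.

\item Ruberman \cite{Rub98,Rub99,Rub01} constructed diffeomorphisms of closed simply connected $4$-manifolds that are homotopic but not smoothly isotopic to the identity, and showed that they can generate groups of infinite rank. Our diffeomorphisms are versions of his. We compute their invariants with the gluing formula of Baraglia and Konno \cite{BK20}.

\item Konno, Mallick and Taniguchi \cite{KMT23} showed that boundary Dehn twists on compact contractible $4$-manifolds can be nontrivial rel boundary. Krushkal, Mukherjee, Powell and Warren \cite{KMPW24} showed that a diffeomorphism of a compact simply connected $4$-manifold that becomes isotopic to the identity after one stabilization can be supported in a compact contractible submanifold. Konno and Mallick \cite{KM24} showed that the infinitely generated groups detected by families Seiberg--Witten theory cannot be localized to a locally flat rational homology ball.

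\item Freedman and Taylor \cite{FT86} showed that smooth obstructions in $h$-cobordisms can be removed by summing with a suitable exotic $\R^4$. Section~\ref{sec:corks} contains a version of their idea, with control over where the added piece embeds.

\item Gadgil \cite{Gad10} introduced end Floer homology, the direct limit of Floer groups along an exhaustion, and proved it nonzero by embedding the stages of an exhaustion in closed manifolds. Eli, Hom and Lidman \cite{EHL26} used it to distinguish exotic $\R^4$'s. They showed that positive kinky handles kill fundamental group while transmitting Floer classes, whereas negative ones annihilate those classes.
\end{enumerate}

Suppose a diffeomorphism is supported in an exotic $\R^4$ inside a closed manifold, and is nontrivial in the closed manifold. Then it is not isotopic to the identity through \emph{compactly supported} diffeomorphisms of the $\R^4$. We claim no novelty for statements of this kind, and they do not answer Gompf's question. For instance, every boundary Dehn twist becomes isotopic to the identity on the interior of its manifold, by rotating the end. The difficulty is to prevent a diffeomorphism from escaping to infinity.

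\begin{remark}
Our examples are large: they have compact subsets that do not embed in the standard $\R^4$. This is forced by the method; see Remark~\ref{rem:large}. We do not know whether $\ker r$ can be nontrivial for a small exotic $\R^4$.
\end{remark}

\subsection{Overview of proof strategy}

Our argument resembles those of \cite{Gad10,EHL26}, which push an invariant of a compact piece along an exhaustion, and determine which pieces transmit it and which annihilate it. Here the invariant belongs to a diffeomorphism, and both kinds of piece are used at once.

Our exhaustions are by flat balls, whose boundaries are not smooth. So in place of a class in Floer homology, we record its pairings with caps, which are Seiberg--Witten invariants of diffeomorphisms of closed manifolds. The direct limit is a group $\cE(R)$, which receives a homomorphism $\Theta$ from the compactly supported diffeomorphisms of $R$.

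The annihilating piece is a compact manifold $G$, which we call a solvent. It kills the invariant of any diffeomorphism supported outside a ball around it. If $h$ is trivial in $\cD(R)$, then its support can be pushed off any compact set. Hence $\Theta$ descends to $\ker r$ as soon as $R$ contains $G$.

It remains to build an $R$ that contains $G$ and in which $\Theta$ is still nonzero. We find $G$ in one flat ball of a closed manifold, and a diffeomorphism with nonzero invariant in another. Theorem~\ref{thm:engulf} puts them in a common ball, where the support of the diffeomorphism necessarily runs through the region around $G$. Iterating gives infinite rank. The engulfing theorem, the solvent and the localized diffeomorphism all come from Theorem~\ref{thm:carrier}, which is proved by building towers of immersed disks in two places simultaneously.

\subsection{Organization}

Section~\ref{sec:background} collects background on flat balls and corks. Section~\ref{sec:SW} reviews the Seiberg--Witten invariants of diffeomorphisms. In Section~\ref{sec:end} we define $\cE(R)$ and prove that $\Theta$ descends. Section~\ref{sec:engulf} proves Theorem~\ref{thm:engulf}. In Section~\ref{sec:corks} we construct solvents and localize diffeomorphisms. Section~\ref{sec:proofs} proves Theorem~\ref{thm:main} and Corollary~\ref{cor:many}.

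Throughout, manifolds are connected and oriented. Diffeomorphisms and codimension-zero embeddings preserve orientation. Homology has integer coefficients. We write $S=S^2\times S^2$, and $kS$ for the connected sum of $k$ copies. For a closed smooth manifold $Q$, we write $Q^\circ$ for the complement of a smooth open ball.

\section{4-manifold background}\label{sec:background}

\subsection{Flat balls}

We use Freedman's theorems \cite{Fre82,FQ90} that every homology $3$-sphere bounds a contractible topological $4$-manifold, that a compact contractible $4$-manifold with boundary $S^3$ is a ball, and that compact simply connected $5$-dimensional $h$-cobordisms rel boundary are topological products. We also need the simply connected case of the sum decomposition theorem.

\begin{theorem}[{\cite[Theorem 10.3]{FQ90}}]\label{thm:FQ}
Let $O$ be a simply connected topological $4$-manifold without boundary, not necessarily compact. Let $\Lambda\subset H_2(O)$ be a finitely generated free subgroup on which the intersection form is unimodular. Then $O$ contains a compact simply connected submanifold $C$, with boundary a bicollared $3$-sphere, such that $H_2(C)$ maps isomorphically onto $\Lambda$.
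\end{theorem}

The Kirby--Siebenmann invariant of $C$ is not prescribed, and plays no role for us.

\begin{lemma}\label{lem:ball}
Let $W$ be homeomorphic to the complement of a point in a closed simply connected $4$-manifold, and let $L\subset W$ be compact. Suppose that the unbounded component of $W-L$ contains a simply connected open set $V$ with $H_2(V)\to H_2(W)$ onto. Then $L$ lies in the interior of a flat ball.
\end{lemma}

\begin{proof}
Lift a basis of $H_2(W)$ to $H_2(V)$, and let $C\subset V$ be given by Theorem~\ref{thm:FQ}. Adding the missing point to $W-\Int C$ gives a compact contractible manifold with boundary $S^3$. Thus $W-\Int C$ is homeomorphic to $B^4-\{0\}$. Since $C$ lies in the unbounded component of $W-L$, some polygonal arc from $\partial B^4$ to $0$ misses $L$. Removing a thin open regular neighborhood of the union of $\partial B^4$ and this arc leaves the required ball.
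\end{proof}

\begin{lemma}\label{lem:split}
Let $\Omega$ be a compact simply connected $4$-manifold, and let $Y$ be a boundary component that is a homology sphere. Then $\Omega$ is homeomorphic rel boundary to $\Delta\#\Omega'$, where $\Delta$ is compact and contractible with boundary $Y$.
\end{lemma}

\begin{proof}
Choose $\Delta$, and let $\Delta_0$ be the complement of an open ball in $\Delta$. Attach $\Delta_0\times I$ to $\Omega\times I$ by identifying $Y\times I$ with a product region parallel to $Y$ in the interior of $\Omega\times\{1\}$. The result is a cobordism rel boundary from $\Omega$ to $\Delta\#(\Omega\cup_Y-\Delta)$. The cobordism and both of its ends are simply connected, and $H_*(\Delta_0,Y)=0$. So it is an $h$-cobordism, hence a topological product.
\end{proof}

\begin{lemma}\label{lem:embed}
Let $K$ be a compact subset of a smoothing $R_0$ of $\R^4$. For some $j$, a neighborhood of $K$ embeds smoothly in the interior of a flat ball in $jS$.
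\end{lemma}

\begin{proof}
Choose a flat ball $B\subset R_0$ with $K\subset \Int B$, and a compact smooth submanifold containing $B$ in its interior. The double of this submanifold is spin and has signature zero. Spin surgeries on circles disjoint from $B$ make it simply connected. By Wall \cite{Wal64b}, it becomes diffeomorphic to some $jS$ after stabilizations, which we also perform away from $B$.
\end{proof}

\subsection{Stabilization and corks}

The next lemma goes back to Mandelbaum and Moishezon; see \cite{Gom91}.

\begin{lemma}\label{lem:neck}
Let $X_1\#_FX_2$ be a fiber sum of compact smooth $4$-manifolds along square-zero tori with simply connected complements. Then, rel boundary,
\[ (X_1\#_FX_2)\#S\#\CPbar\cong X_1\#X_2\#2S\#\CPbar. \]
\end{lemma}

\begin{proof}
Attaching $T^2\times D^1\times D^2$ to $(X_1\sqcup X_2)\times I$ gives a cobordism to $X_1\#_FX_2$ with handles of indices $1,2,2,3$. The level below the $3$-handle is obtained from $X_1\#X_2$ by surgery on two circles, and from $X_1\#_FX_2$ by surgery on one. Both manifolds are simply connected, so each surgery adds an $S^2$-bundle over $S^2$ as a summand. After a blowup, the two bundles give the same result.
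\end{proof}

\begin{theorem}[Wall \cite{Wal64a}]\label{thm:Wall}
Let $W$ be a compact smooth simply connected $4$-manifold with homology sphere boundary and indefinite intersection form. Every isometry of $H_2(W\#S)$ is induced by a diffeomorphism that is the identity near the boundary.
\end{theorem}

We use the cork theorem of Curtis--Freedman--Hsiang--Stong \cite{CFHS96} and Matveyev \cite{Mat96} in the following relative form. It is established in the proof of \cite[Theorem 1.16]{MS21}; see \cite[Remark 1.9]{MS21} for item (3).

\begin{theorem}\label{thm:cork}
Let $W_0,W_1$ be compact smooth simply connected $4$-manifolds with the same homology sphere boundary and isomorphic intersection forms. They are joined by a smooth $h$-cobordism rel boundary with $k$ handles of index $2$, $k$ handles of index $3$, and no others, for some $k$. For any such $h$-cobordism, there are compact contractible submanifolds $A_i\subset\Int W_i$ and an identification $W_0-\Int A_0=W_1-\Int A_1$, extending the identity on $\partial W_0$, such that:
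\begin{enumerate}
\item $A_0\#kS\cong A_1\#kS$ rel boundary;
\item $A_0\cup-A_0$ and $A_1\cup-A_0$ are both diffeomorphic to $S^4$;
\item $\pi_1(\partial W_0)\to\pi_1(W_0-\Int A_0)$ is onto.
\end{enumerate}
\end{theorem}

The manifold in (1) is the middle level of a contractible sub-$h$-cobordism containing all of the handles. We call a pair $(A_0,A_1)$ satisfying (1) and (2) a \emph{$k$-stable cork}.

\subsection{Nuclei}\label{sec:nuclei}

The $K3$ surface contains two disjoint nuclei $N_1,N_2$ \cite{GM93}. Each is a regular neighborhood of a cusp fiber and a section of an elliptic fibration. Each is simply connected, with hyperbolic intersection form and homology sphere boundary, and $K3-\Int N_1$ is simply connected; see \cite{GS99}. Let $F_i\subset N_i$ be a regular fiber. The section is a sphere in $N_i$ meeting $F_i$ once, so deleting $F_i$ from a simply connected manifold containing $N_i$ leaves it simply connected. For the rest of the paper, fix
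\[ N=(K3-\Int N_1)\#\CPbar. \]
Its intersection form is odd, with $b^+=2$ and $b^-=19$.

\section{Seiberg--Witten preliminaries}\label{sec:SW}

Let $Z$ be a closed smooth simply connected $4$-manifold with $b^+\ge3$ and a fixed homology orientation. Let $\s$ be a spin$^c$ structure whose Seiberg--Witten moduli space has formal dimension $d(\s)=-1$, and let $h$ be a diffeomorphism preserving $\s$. Counting solutions along a generic path from a metric and perturbation to their pullback by $h$ gives an invariant $\SW(h,\s)$. Let $\s_0$ be the spin structure on $S$.

\begin{theorem}[Ruberman \cite{Rub98,Rub01}; Baraglia--Konno {\cite[Section 9]{BK20}}]\label{thm:SW}
\leavevmode
\begin{enumerate}
\item The count $\SW(h,\s)\in\Z/2$ depends only on the isotopy class of $h$. It is additive under composition, and natural under diffeomorphisms of $Z$.
\item On diffeomorphisms acting trivially on homology, it lifts to a $\Z$-valued invariant with the same properties, where naturality holds up to sign. For each such $h$, it is nonzero for only finitely many $\s$.
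\item Let $Z=X\#S$, and let $\ft$ be a spin$^c$ structure on $X$ with $d(\ft)=0$. If $\rho$ is a diffeomorphism of $S$ that fixes a ball and acts by $-1$ on $H_2(S)$, then
\[ \SW(\id\#\rho,\ \ft\#\s_0)\equiv \SW(X,\ft)\pmod 2. \]
\end{enumerate}
\end{theorem}

For homologically trivial $h$, we write $\SW_Z(h)\in\bigoplus_{\s}\Z$ for the collection of all the integer invariants.

\begin{lemma}\label{lem:vanish}
If $h$ is homologically trivial and is the identity on a smoothly embedded copy of $S^\circ$, then $\SW_Z(h)=0$.
\end{lemma}

\begin{proof}
This is the usual vanishing argument for connected sums. Fix $\s$. Give $S$ a metric of positive scalar curvature and a small generic perturbation. Since $b^+(S)=1$, there are no solutions on $S$, reducible or irreducible. Because $h$ is the identity on $S^\circ$, the path defining $\SW(h,\s)$ can be taken constant on $S^\circ$ and on the connected sum neck. If there were solutions along the path for arbitrarily long necks, a subsequence would converge to a solution on $S$. So the count is zero.
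\end{proof}

\section{An end invariant for diffeomorphisms}\label{sec:end}

Let $R$ be a smoothing of $\R^4$, and let $\Diff_c$ denote the group of compactly supported diffeomorphisms.

\begin{definition}
A \emph{closure} of a flat ball $B\subset R$ is a closed smooth simply connected $4$-manifold $Z$ with $b^+\ge3$, together with disjoint smooth embeddings of $N$ and of a neighborhood of $B$, such that $Z-N$ is simply connected.
\end{definition}

An element $h\in\Diff_c(\Int B)$ extends by the identity over any closure $Z$. The extension is homologically trivial, since $H_2(Z-B)\to H_2(Z)$ is onto. Define
\[ \cH(B)=\Diff_c(\Int B)\big/\{h : \SW_Z(h)=0\text{ for every closure $Z$ of $B$}\}. \]
This is a torsion-free abelian group. If $B\subset B'$, then every closure of $B'$ is a closure of $B$, so extension by the identity induces a homomorphism $\cH(B)\to\cH(B')$. Set
\[ \cE(R)=\varinjlim_B\cH(B), \]
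where $B$ runs over the flat balls of $R$. The limit can be computed from any exhaustion by flat balls. There is a tautological surjective homomorphism $\Theta\colon\Diff_c(R)\to\cE(R)$.

\begin{definition}
A \emph{solvent} is a compact smooth $4$-manifold $G$, with connected nonempty boundary, such that the boundary sum $N\natural G$ contains a smoothly embedded copy of $S^\circ$.
\end{definition}

\begin{theorem}\label{thm:descend}
Suppose that a solvent $G$ embeds smoothly in $R$. If $h\in\Diff_c(R)$ is isotopic to the identity through arbitrary diffeomorphisms of $R$, then $\Theta(h)=0$. Consequently, $\Theta$ induces a surjective homomorphism $\ker r\to\cE(R)$.
\end{theorem}

\begin{proof}
Choose a flat ball $B_0\subset R$ with $G\subset\Int B_0$. Let $h_t$ be an isotopy from the identity to $h$. By isotopy extension, there is a compactly supported isotopy $k_t$, starting at the identity, that agrees with $h_t$ near $B_0$. Then $h'=k_1^{-1}h$ is the identity near $B_0$. Choose a flat ball $B$ whose interior contains $B_0$ and the supports of $h$ and $k_t$. It suffices to show that $\SW_Z(h)=0$ for every closure $Z$ of $B$.

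In $Z$, the diffeomorphism $h'$ is isotopic to $h$, and is the identity near $B_0\cup N$. Choose a smooth arc $\alpha$ from $\partial G$ to $\partial N$, with interior disjoint from $G\cup N$. We take it to consist of an initial segment in the neighborhood of $B_0$ fixed by $h'$, followed by a segment in $Z-B_0-N$. The latter manifold is simply connected, since it is the complement of a flat ball in $Z-N$. So $h'(\alpha)$ is homotopic to $\alpha$ rel endpoints in the complement of $G\cup N$.

Homotopic arcs in a $4$-manifold are isotopic. Hence $h'$ is isotopic to a diffeomorphism $h''$ that is the identity near $G\cup N$ and fixes $\alpha$ pointwise. Its action on the normal bundle of $\alpha$ defines an element of $\pi_1(SO(3))=\Z/2$. Therefore $(h'')^2$ is isotopic to a diffeomorphism that is the identity on a neighborhood of $N\cup\alpha\cup G$. This neighborhood contains $N\natural G$, and hence $S^\circ$. By Lemma~\ref{lem:vanish}, $2\SW_Z(h)=0$. The invariants are integers, so $\SW_Z(h)=0$.

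The last assertion holds because $\ker r$ is the image of $\Diff_c(R)$ in $\cD(R)$.
\end{proof}

\section{Engulfing}\label{sec:engulf}

\subsection{A key theorem}

In this subsection, $W$ is a smooth simply connected $4$-manifold with nonempty boundary, not necessarily compact. We assume that $H_2(W)$ is finitely generated and free, with unimodular intersection form. A \emph{carrier} in $W$ is a simply connected, relatively open subset $V$ for which $H_2(V)\to H_2(W)$ is onto. We write $\Fr P$ for the frontier of a subset $P$ of $W$.

\begin{theorem}\label{thm:carrier}
Let $V,V'$ be carriers containing a common point $w\in\partial W$. There are a diffeomorphism $\phi$, smoothly isotopic to the identity with compact support in the interior of $W$, and a compact smooth codimension-zero submanifold $P\subset V\cap\phi(V')$, such that:
\begin{enumerate}
\item $P$ meets $\partial W$ in a $3$-ball around $w$, and $\partial P$ is connected;
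\item $P$ contains a carrier that contains $w$.
\end{enumerate}
\end{theorem}

The proof is a variant of Casson's construction of his handles \cite{Cas86}. We recall two facts about generically immersed disks in a $4$-manifold; see \cite{Cas86} and \cite[Chapter 1]{FQ90}.

First, a finger move changes the fundamental group of the complement by killing a commutator of two conjugates of meridians. Any such commutator can be killed by a suitable choice of guiding arc. In particular, finger moves preserve simple connectivity of the complement.

Second, two collections of disks that are homotopic rel boundary become regularly homotopic once local kinks have been added to match their normal Euler numbers. A generic regular homotopy consists of isotopies, finger moves and Whitney moves. Since finger moves are guided by arcs, general position lets us do all of them first. Reading the Whitney moves backwards, we see that \emph{two regularly homotopic collections become ambiently isotopic rel boundary after finger moves on each}.

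\begin{proof}[Proof of Theorem~\ref{thm:carrier}]
We construct compact smooth submanifolds $P_0\subset P_1\subset\cdots$, each a neighborhood of its predecessor and each meeting $\partial W$ in a $3$-ball around $w$. We also construct diffeomorphisms $\phi_i$, isotopic to the identity with compact support in the interior of $W$. They will satisfy:
\begin{enumerate}
\item[(a)] $P_i\subset V\cap\phi_i(V')$;
\item[(b)] the complements of $P_i$ in $V$, in $\phi_i(V')$ and in $W$ are simply connected;
\item[(c)] $P_i$ is built from a half-ball by adding $1$- and $2$-handles, and $\pi_1(P_i)$ is free;
\item[(d)] for $i\ge1$, the map $H_2(P_i)\to H_2(W)$ is an isomorphism and $\pi_1(P_{i-1})\to\pi_1(P_i)$ is trivial.
\end{enumerate}
Let $P_0\subset V\cap V'$ be a small half-ball at $w$, and let $\phi_0=\id$. Suppose that $P_i$ and $\phi_i$ have been constructed. Let $U$, $U'$ and $E$ be the closures of the complements of $P_i$ in $V$, $\phi_i(V')$ and $W$, respectively. Each is simply connected and contains $\Fr P_i$.

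\emph{Step 1: homotopic disks.} We find a link $\{\gamma_j\}$ in $\Fr P_i$, and immersed disks $d_j\subset U$ and $d_j'\subset U'$ bounded by $\gamma_j$, with $d_j$ homotopic to $d'_j$ rel boundary in $E$.

If $i=0$, take an unlink with one component for each element of a basis of $H_2(W)\cong H_2(W,P_0)$. Choose $d_j$ and $d_j'$ both to represent the $j$th basis element. This is possible by the Hurewicz theorem, since $V$ and $V'$ are carriers. The same theorem shows that the two disks are homotopic in $E$.

If $i\ge1$, let the $\gamma_j$ represent a free basis of $\pi_1(P_i)$. They can be chosen in $\Fr P_i$ by (c). Take any disks $d_j\subset U$ and $d'_j\subset U'$. The sphere $d_j\cup-d_j'$ lies in $E$, so it has zero intersection with $H_2(P_i)=H_2(W)$. It is therefore null-homologous in $W$. By the Mayer--Vietoris sequence of $W=P_i\cup E$, its class in $H_2(E)$ comes from $H_2(\Fr P_i)$, and hence from $H_2(U)=\pi_2(U)$. Changing $d_j$ by a sphere in $U$ makes this class zero in $H_2(E)=\pi_2(E)$.

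Write $d=\bigcup d_j$ and $d'=\bigcup d_j'$. Distinct disks are allowed to intersect. After adding local kinks, we may assume that $d$ and $d'$ are regularly homotopic in $E$ and agree near their boundaries.

\emph{Step 2: simply connected complements.} Let $P^+$ be a regular neighborhood of $P_i\cup d$. Up to homotopy, it is obtained from $P_i$ by attaching $2$-cells along the $\gamma_j$, which gives a simply connected space, and then identifying pairs of points. Thus $\pi_1(P^+)$ is free, $\pi_1(P_i)\to\pi_1(P^+)$ is trivial, and $H_2(P^+)\to H_2(W)$ is an isomorphism.

By excision and duality,
\[ H_2(V,V-P^+)\cong H^2(P^+)\cong\operatorname{Hom}(H_2(W),\Z). \]
The map from $H_2(V)$ to this group is given by the intersection form. It is onto, because $V$ is a carrier and the form is unimodular. Since $H_1(V)=0$, the exact sequence of the pair gives $H_1(V-P^+)=0$.

So $\pi_1(U-d)$ is perfect. It is generated by conjugates of the finitely many meridians of $d$, because $U$ is simply connected. Each meridian is therefore a finite product of commutators of conjugates of meridians, and finitely many finger moves in $U$ make $U-d$ simply connected. Then $E-d$ is simply connected as well, since its fundamental group is normally generated by the same meridians. In the same way, we make $U'-d'$ and $E-d'$ simply connected.

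\emph{Step 3: matching the disks.} The collections $d$ and $d'$ become ambiently isotopic in $E$ after finger moves on each. Since $E-d$ is simply connected, an arc guiding a finger move on $d$ can be isotoped, rel its ends, into $U-d$. After this move the two complements are still simply connected. So, up to isotopy, all of the finger moves on $d$ can be performed in $U$. Likewise, those on $d'$ can be performed in $U'$.

We obtain new collections $d\subset U$ and $d'\subset U'$, with simply connected complements, and an isotopy carrying $d'$ to $d$. It has compact support in the interior of $W$ and fixes $P_i$. Let $\phi_{i+1}$ be $\phi_i$ followed by the end of this isotopy. Let $P_{i+1}$ be a thin regular neighborhood of $P_i\cup d$. Properties (a)--(d) hold, which completes the induction.

\emph{Step 4: a finite stage suffices.} By (d), the interior of $\bigcup_iP_i$ is simply connected, and its second homology maps isomorphically to $H_2(W)$. Theorem~\ref{thm:FQ} gives a compact simply connected topological submanifold $C$ in this interior, with $3$-sphere boundary, that carries all of $H_2(W)$. By compactness, $C\subset\Int P_i$ for some $i$. Join $C$ to a small half-ball at $w$ by a topological $1$-handle in $P_i$. The relative interior of the result is a carrier containing $w$. Take $P=P_i$ and $\phi=\phi_i$. The boundary of $P$ is connected by (c).
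\end{proof}

\subsection{Proof of the engulfing theorem}

\begin{proof}[Proof of Theorem~\ref{thm:engulf}]
Remove from $W$ a standard open neighborhood of a smooth proper ray, with closure disjoint from $B\cup B'$. This leaves a manifold $W'$ with boundary $\R^3$, homotopy equivalent to $W$. The sets $W'-B$ and $W'-B'$ are carriers in $W'$, and both contain its boundary. By Theorem~\ref{thm:carrier}, there is a diffeomorphism $\phi$ such that $B\cup\phi(B')$ misses a carrier that meets $\partial W'$. The interior of this carrier lies in the unbounded component of $W-(B\cup\phi(B'))$, since it is joined to infinity through the removed neighborhood. Apply Lemma~\ref{lem:ball}.
\end{proof}

\section{Corks, solvents and diffeomorphisms}\label{sec:corks}

We identify $A\#Q$ with the boundary sum $A\natural Q^\circ$. A stable cork twist can be undone using only a topologically trivial part of the stabilizing summand:

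\begin{proposition}\label{prop:fix}
Let $(A_0,A_1)$ be a $k$-stable cork, and let $Q=kS$. There is a diffeomorphism
\[ \Psi\colon A_0\natural Q^\circ\to A_1\natural Q^\circ \]
that is the identity near the boundary and on a compact smooth submanifold $P\subset Q^\circ$. Here $P$ misses the boundary sum region, has connected boundary, meets $\partial Q^\circ$ in a $3$-ball around a point $w$, and contains a carrier of $Q^\circ$ containing $w$.
\end{proposition}

\begin{proof}
Start with any diffeomorphism $\Psi$ that is the identity near the boundary. Let $V$ be $Q^\circ$ with the boundary sum $3$-ball removed, viewed as a subset of either $A_i\natural Q^\circ$. Then $V$ and $\Psi^{-1}(V)$ are carriers in $A_0\natural Q^\circ$ with a common boundary point $w$. Apply Theorem~\ref{thm:carrier}, and replace $\Psi$ by $\Psi\phi^{-1}$. We obtain $P\subset V$ of the stated form with $\Psi(P)\subset V$.

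Now glue $-A_0$ to the boundaries of the source and target, and extend $\Psi$ by the identity. Since $A_i\cup-A_0\cong S^4$, both closed manifolds are identified with $Q$ by maps that are the identity on $Q^\circ$. This produces a diffeomorphism $\eta$ of $Q$ that agrees with $\Psi$ on $P$. It is the identity near the $3$-ball $b=P\cap\partial Q^\circ$.

Let $D=Q-\Int Q^\circ$. Both $D$ and $\eta(D)$ are half-balls attached to $\Psi(P)$ along $b$, and they agree near $b$. Shrinking them towards $b$ shows that they are isotopic in the complement of $\Psi(P)$. So, without changing $\eta|_P$, we may assume that $\eta$ is the identity near $D$. Then $(\id\natural\,\eta^{-1})\circ\Psi$ is the required diffeomorphism.
\end{proof}

\begin{corollary}\label{cor:solvent}
For some $k$, there is a solvent $G$ that embeds smoothly in the interior of a flat ball in $kS$.
\end{corollary}

\begin{proof}
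The manifold $N'=(-N_1)\#S\#17\CPbar$ has the same boundary as $N$. Its intersection form is also odd, with $b^+=2$ and $b^-=19$, so the two forms are isomorphic. By Theorem~\ref{thm:cork}, there is a $k$-stable cork $(A_0,A_1)$ with $A_0\subset N$, such that replacing $A_0$ by $A_1$ gives $N'$.

Let $P\subset Q^\circ$ be as in Proposition~\ref{prop:fix}, and let $G$ be the closure of $Q^\circ-P$. Its boundary is diffeomorphic to $\partial P$, so is connected. Restricting $\Psi$ gives $A_0\natural G\cong A_1\natural G$ rel boundary. The interior of $N\natural G$ contains $A_0\natural G$, formed from $A_0$, a slightly shrunken copy of $G$, and an arc. Replacing $A_0$ by $A_1$ therefore does not change $N\natural G$ up to diffeomorphism. Thus $N\natural G\cong N'\natural G$, which contains $S^\circ$.

Finally, by Theorem~\ref{thm:FQ} the interior of $P$ contains a compact simply connected submanifold $C$ with bicollared $3$-sphere boundary that carries $H_2(Q)$. Then $Q-\Int C$ is a flat ball with $G$ in its interior.
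\end{proof}

Next we localize Ruberman's construction. A diffeomorphism $\rho$ of $S^\circ$ that is the identity near the boundary extends by the identity over each $A_i\natural S^\circ$, and we denote the extensions by $\rho$ as well.

\begin{proposition}\label{prop:local}
Let $(A_0,A_1)$ be a $1$-stable cork. There are diffeomorphisms $\Psi\colon A_0\natural S^\circ\to A_1\natural S^\circ$ and $\rho\colon S^\circ\to S^\circ$, each the identity near the boundary, such that $\rho$ acts by $-1$ on $H_2(S)$ and
\[ f=\Psi^{-1}\rho\,\Psi\rho^{-1} \]
is the identity on a carrier of $A_0\natural S^\circ$ that meets the boundary.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:fix}, choose $\Psi$ to be the identity on a carrier $V_1\subset S^\circ$ containing a boundary point $w$. Let $\rho$ be the product of a reflection on each $S^2$ factor, isotoped to fix a ball. Apply Theorem~\ref{thm:carrier} in $S^\circ$ to $V_1$ and $\rho(V_1)$, and replace $\rho$ by $\phi\rho$. Now $V_1\cap\rho(V_1)$ contains a carrier $V_2$ containing $w$. For $x\in V_2$, both $x$ and $\rho^{-1}(x)$ are fixed by $\Psi$, so $f(x)=x$.
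\end{proof}

\section{Proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:many}}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $G$ and $k$ be as in Corollary~\ref{cor:solvent}, and let $j$ be given for $K$ by Lemma~\ref{lem:embed}. Fix $m\ge j+k+1$.

\emph{Step 1: the ambient manifold.} Form a chain of $m+2$ copies of $K3$, by fiber summing $F_2$ in each copy to $F_1$ in the next. Blow up once in the first copy, and once in the last copy away from $N_1$. Call the result $X$.

By the product formula for fiber sums along tori in cusp neighborhoods \cite[Section 3]{FS98} and the blowup formula, the Seiberg--Witten series of $X$ is, up to sign, a product of factors $(e^F-e^{-F})^2$ and $e^E+e^{-E}$. Here the $F$ are the classes of the gluing tori, and the $E$ are the exceptional classes. An extreme term of this product gives a spin$^c$ structure $\ft$ with $d(\ft)=0$ and $\SW(X,\ft)=\pm1$.

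Cut $X$ along the copies of $\partial N_1$ in the last two $K3$ surfaces. This gives
\[ X=W_1\cup\Omega\cup N. \]
The piece $W_1$ is the blown-up chain of $m$ copies of $K3$ and one copy of $N_1$. The piece $\Omega$ is the fiber sum of $K3-\Int N_1$ and $N_1$. By Section~\ref{sec:nuclei}, all three pieces are simply connected. Set
\[ W_0=mK3\#N_1\#mS\#\CPbar,\qquad X_0=W_0\cup\Omega\cup N,\qquad M=X_0\#S, \]
where the last sum is taken in $W_0$. The Seiberg--Witten invariants of $X_0$ vanish, since it is a connected sum of two manifolds with $b^+>0$.

By Lemma~\ref{lem:split}, there is a bicollared topological $3$-sphere in $\Omega$ that separates its two boundary components, and whose side adjacent to $W_0$ is a punctured contractible manifold. Let $W^+\subset M$ be the open side of this sphere containing $W_0\#S$. Then $W^+$ is a smooth manifold homeomorphic to the complement of a point in a closed simply connected $4$-manifold. It is disjoint from $N$, and $H_2(W^+)=H_2(W_0\#S)$. Also, $M-N$ is simply connected.

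\emph{Step 2: one diffeomorphism.} Applying Lemma~\ref{lem:neck} to the $m$ fiber sums in $W_1$ gives $W_0\#S\cong W_1\#S$ rel boundary. The forms of $W_0$ and $W_1$ are odd and indefinite, with the same rank and signature, so they are isomorphic. By Theorem~\ref{thm:Wall}, we may take the diffeomorphism to carry $H_2(W_0)$ to $H_2(W_1)$ and to interchange the classes of the two factors of $S$. Gluing the traces of the two stabilizations by this map gives an $h$-cobordism with a single $2$-handle and a single $3$-handle. Theorem~\ref{thm:cork} then provides a $1$-stable cork $(A_0,A_1)$ with $A_i\subset W_i$.

Perform the stabilization inside $A_0$, so that $A_0\natural S^\circ\subset M$. Let $\Psi$, $\rho$ and $f$ be as in Proposition~\ref{prop:local}. Extending by the identity, we view $\Psi$ as a diffeomorphism $M\to X\#S$, and $f$ as a diffeomorphism of $M$.

We claim that $f$ is supported in the interior of a flat ball $B_f\subset W^+$. The complement of $A_0\natural S^\circ$ in $W^+$ is simply connected. Indeed, by Theorem~\ref{thm:cork}(3) its fundamental group is generated by that of $\partial W_0$, which dies in the punctured contractible part of $W^+$. Join this complement, across a small $3$-ball in the boundary, to the interior of the carrier fixed by $f$. The result is an unbounded simply connected open set that carries $H_2(W^+)$ and misses the support of $f$. The claim follows from Lemma~\ref{lem:ball}. In particular, $f$ is homologically trivial.

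Let $\s=\Psi^*(\ft\#\s_0)$, so that $d(\s)=-1$. Since $\Psi$ carries $H_2(S)$ to itself, $c_1(\s)$ vanishes on $H_2(S)$. Hence $\s=\ft_0\#\s_0$ for a spin$^c$ structure $\ft_0$ on $X_0$ with $d(\ft_0)=0$. By Theorem~\ref{thm:SW},
\begin{align*}
\SW(f,\s)&\equiv \SW(\id_X\#\rho,\ \ft\#\s_0)+\SW(\id_{X_0}\#\rho,\ \ft_0\#\s_0)\\
&\equiv \SW(X,\ft)+\SW(X_0,\ft_0)\equiv1\pmod2.
\end{align*}
So the integer $\SW(f,\s)$ is nonzero.

\emph{Step 3: infinite rank.} Let $c$ be the Poincar\'e dual of $c_1(\s)$. Let $e\in H_2(S)$ be the class of a factor of the last summand, and let $y$ be twice the exceptional class of $W_0$. Then $c\cdot e=0$. Also $c\cdot y\ne0$, because $c$ is characteristic. The formula
\[ T(x)=x+(x\cdot e)y-(x\cdot y)e+2(x\cdot e)e \]
defines an isometry of $H_2(M)$ supported on $H_2(W_0\#S)$, and $T^n(c)=c-n(c\cdot y)e$. By Theorem~\ref{thm:Wall}, $T$ is induced by a diffeomorphism $g$ supported in $W_0\#S$.

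The diffeomorphism $g^nfg^{-n}$ is supported in the flat ball $g^n(B_f)\subset W^+$. Its invariant is nonzero in the spin$^c$ structure $g^n_*\s$, and these structures are distinct for distinct $n$. A finite rank subgroup of $\bigoplus_\s\Z$ is supported on finitely many summands. Therefore the elements $\SW_M(g^nfg^{-n})$, for $n\ge0$, generate a subgroup of infinite rank.

\emph{Step 4: the exotic $\R^4$.} The manifold $W_0$ has $jS\#kS$ as a connected summand. We may form the connected sums away from the flat balls of Lemma~\ref{lem:embed} and Corollary~\ref{cor:solvent}. So $W^+$ contains flat balls whose interiors contain smoothly embedded copies of $G$ and of a neighborhood of $K$. By Theorem~\ref{thm:engulf}, a single flat ball $B_0\subset W^+$ contains such copies in its interior.

Apply Theorem~\ref{thm:engulf} repeatedly, to obtain flat balls $B_{n+1}\subset W^+$ and diffeomorphisms $\phi_n$, isotopic to the identity, with
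\[ B_n\cup\phi_ng^n(B_f)\subset\Int B_{n+1}. \]
Let $R=\bigcup_n\Int B_n$. This is an open subset of $M$, and it is homeomorphic to $\R^4$ by Brown's theorem on monotone unions of open cells \cite{Bro61}. The diffeomorphisms
\[ f_n=\phi_n\,g^nfg^{-n}\,\phi_n^{-1} \]
have compact support in $R$, and $\SW_M(f_n)=\SW_M(g^nfg^{-n})$ by isotopy invariance.

The manifold $M$ is a closure of every flat ball in $R$. So the maps $\SW_M\colon\cH(B)\to\bigoplus_\s\Z$ pass to the direct limit $\cE(R)$. Since $R$ contains the solvent $G$, Theorem~\ref{thm:descend} gives a homomorphism
\[ \ker r\longrightarrow\cE(R)\longrightarrow\bigoplus_\s\Z \]
sending the class of $f_n$ to $\SW_M(f_n)$. Its image is an infinite rank subgroup of a countable free abelian group, and is therefore isomorphic to $\Z^\infty$. Finally, $R$ is exotic, because $\ker r$ is trivial for the standard $\R^4$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:many}]
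We use the following consequence of Taubes' theorem on periodic ends \cite{Tau87}, stated in \cite[Section 3]{Gom18}. There is a compact submanifold $K_L$ of an exotic $\R^4$ with this property: if $K_L\subset R'\subset R''$, where $R'$ and $R''$ are homeomorphic to $\R^4$ and $R'$ has compact closure in $R''$, then $R'$ and $R''$ are not diffeomorphic.

Carry out the construction above with $K=K_L$. Identify $R$ topologically with $\R^4$, and let $R_t$ be the open ball of radius $t$. Choose finitely many of the $f_i$ whose invariants span a subgroup of rank at least $n$. For all sufficiently large $t$, the manifold $R_t$ contains $K_L$, $G$ and the supports of these $f_i$. These $R_t$ are pairwise nondiffeomorphic. The last paragraph of the previous proof applies to each of them, and maps its kernel onto a free abelian group of rank at least $n$.
\end{proof}

\begin{remark}\label{rem:large}
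No solvent embeds in the standard $\R^4$. Otherwise we could place it in a small ball in $X-N$, and find $N\natural G$ inside $X$. Then $X$ would have $S$ as a connected summand, contradicting $\SW(X,\ft)\neq0$. So Theorem~\ref{thm:descend} applies only to large exotic $\R^4$'s.
\end{remark}

\begin{remark}
The proof of Theorem~\ref{thm:descend} uses only that the restriction of $h$ to a compact smooth neighborhood $C$ of $B_0$ is isotopic to the inclusion. Thus, if $\SW_M(f_0)\ne0$ as above, the embeddings $f_0^{\,i}|_C\colon C\to R$, for $i\in\Z$, are pairwise nonisotopic. Yet any two of them differ by a compactly supported diffeomorphism of $R$. This cannot happen in the standard $\R^4$.
\end{remark}

\end{document}
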